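\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Area Sweepouts and Cyclic Quadrilaterals\\ in Arbitrary Jordan Loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\startproof{\medskip\noindent{\bf Proof: }}
\def\endproof{$\spadesuit$\medskip}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\im{\operatorname{Im}}

\begin{document}

\maketitle

\begin{abstract}
We prove that every Jordan loop, with no regularity assumed, inscribes all
cyclic quadrilaterals that have a pair of sufficiently short opposite sides.
In particular, every Jordan loop inscribes a nonempty open set of cyclic
shapes. We also show that the circle is the only Jordan loop that does not
inscribe an open set of general quadrilaterals. The proofs combine a degree
argument with a formula for the area swept out by a wedge turning around
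the loop.
\end{abstract}

\section{Introduction}

By a {\it Jordan loop\/} we mean a simple closed plane curve that is only
assumed to be continuous. The loop {\it inscribes\/} a quadrilateral if some
orientation-preserving similarity carries the four vertices into the loop.
The {\it Square Peg Problem\/}, posed by Toeplitz in 1911, asks whether every
Jordan loop inscribes a square. Its history is told in [{\bf M1}] and
[{\bf P}]. A circle inscribes exactly the {\it cyclic\/} quadrilaterals, and
Makeev [{\bf Mak}] asked whether every Jordan loop inscribes all of these.

For regular loops a great deal is now known. Makeev's question has a positive
answer for convex $C^1$ loops [{\bf AA}], [{\bf M2}] and, by a theorem of
Greene and Lobb [{\bf GL1}], for all smooth loops. Asano and Ike
[{\bf AI1}], [{\bf AI2}] inscribe all rectangles in a class of loops that
includes the rectifiable ones. Barber [{\bf B}] inscribes a range of isosceles
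trapezoids in loops that are locally Lipschitz graphs. On the other hand, Pak
[{\bf P}] observed that each cyclic quadrilateral other than an isosceles
trapezoid is missed by some triangle.

For arbitrary loops, the known results concern special families. Vaughan
found an inscribed rectangle (see [{\bf M1}]), Schwartz [{\bf S2}] found a
large connected set of them, and Fung [{\bf F}] found uncountably many rhombi.
The result closest to ours is the recent theorem of Greene and Lobb
[{\bf GL2}] that the inscribed rectangles realize a set of aspect ratios of
positive measure. However, the rectangles form only a curve in the
$3$-dimensional space of cyclic shapes. To our knowledge it has been open
whether an arbitrary Jordan loop inscribes a set of positive measure in this
space, or even in the surface of isosceles trapezoids. Our main result
answers both questions.

\begin{theorem}
\label{main}
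For every Jordan loop $\gamma$ there is an $\epsilon>0$ with the following
property. If $Q$ is a cyclic quadrilateral and two opposite sides of $Q$ are
shorter than $\epsilon\,{\rm diam}(Q)$, then $\gamma$ inscribes $Q$.
\end{theorem}

There is no condition on the angles of $Q$, or on the ratio of the two short
sides. The theorem is sharp in three ways.
\begin{itemize}
\item The circle shows that $Q$ has to be cyclic.
\item The word {\it opposite\/} cannot be replaced by {\it adjacent\/}. The
equilateral triangle is a counterexample, as we check in \S\ref{end}.
\item By Pak's observation, $\epsilon$ has to depend on $\gamma$.
\end{itemize}
Because $\epsilon$ depends on $\gamma$, we do not solve the peg problem for
the square or for any other single trapezoid. Those problems remain open.

For non-convex loops we prove more. Given real numbers $\alpha,\beta$ and
positive numbers $\kappa,\lambda$, let $Q(\alpha,\beta,\kappa,\lambda)$ be the
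quadrilateral with vertices
$$z_1=-\kappa e^{-i\alpha},\qquad z_2=0,\qquad z_3=1,\qquad
z_4=1+\lambda e^{i\beta}.$$
Following [{\bf S1}], we say that an inscribed quadrilateral {\it graces\/}
the loop if its vertices occur along the loop in their own cyclic order.

\begin{theorem}
\label{nonconvex}
For every non-convex Jordan loop $\gamma$ there is an $\epsilon>0$ such that
$\gamma$ inscribes $Q(\alpha,\beta,\kappa,\lambda)$ whenever
$\alpha\in[0,\pi]$ and $|\alpha-\beta|,\kappa,\lambda<\epsilon$. The inscribed
copy can be taken to grace $\gamma$ and to have diameter at least $\epsilon$.
\end{theorem}

\begin{theorem}
\label{circle}
If a Jordan loop is not a circle, then it inscribes a nonempty open subset of
the $4$-dimensional space of all quadrilateral shapes.
\end{theorem}

Our area formula is modeled on the integral formula of Schwartz
[{\bf S1}]. When a figure sweeps around a loop, a suitable area cut off by the
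figure has a derivative that can be read from the figure alone, and this
forces special positions to occur. Related area arguments are due to Karasev
[{\bf K}] and Tao [{\bf T}], and they underlie [{\bf AA}] and [{\bf M2}]. On a
wild loop the areas in question need not make sense. We therefore sweep a
{\it circumscribed\/} figure, which sees only the convex hull. Maximizing the
area produces a chord that meets the hull at the same prescribed angle at both
ends. Such a chord is a degenerate cyclic quadrilateral.

In \S 2 we prove the area formula and find the chord. In \S 3 we give a
criterion, called a fence, for thickening a chord into honest inscribed
quadrilaterals. In \S 4 we build fences. The difficulty there is that the loop
may double back infinitely often near the ends of the chord. For convex loops,
Theorem \ref{main} follows from a theorem of Matschke, stated in \S\ref{end}.

\section{The Area Formula}

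\subsection{Chords and Support Lines}

Let $\gamma:\R\to\C$ be a counterclockwise parametrization of the loop, of
period $1$ and injective on $[0,1)$. Let $K$ be the convex hull of the loop.
On the strip
$$\Sigma=\{(s,t):\ s<t<s+1\}$$
we choose a continuous real-valued argument $\Theta(s,t)$ of
$\gamma(t)-\gamma(s)$. This is the secant angle used by Hopf [{\bf H}]. We
never reduce it modulo $2\pi$. It satisfies
\begin{equation}
\label{flip}
\Theta(t,s+1)=\Theta(s,t)+\pi.
\end{equation}
Indeed, by continuity $\Theta(t,s+1)-\Theta(s,t)$ is a constant $k\pi$ with
$k$ odd. Applying this twice shows that $k$ is the winding number of
$x\mapsto\gamma(x+\frac12)-\gamma(x)$ about $0$. By the Schoenflies Theorem,
there is an embedding $g$ of the closed unit disk with
$g(e^{2\pi ix})=\gamma(x)$. For $r\in[0,1]$, the loops
$\zeta\mapsto g(-\zeta)-g(r\zeta)$, $|\zeta|=1$, all avoid $0$. Taking $r=0$
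gives $k=1$.

We call $(x,\tau)\in\R^2$ a {\it support pair\/} if
\begin{equation}
\label{support}
\tau-\pi\le\Theta(s,x)\le\tau\le\Theta(x,t)\le\tau+\pi
\end{equation}
for all $s\in(x-1,x)$ and $t\in(x,x+1)$. By Equation \ref{flip}, the
inequalities for $s$ are equivalent to those for $t$. They imply that
$\gamma(x)$ lies on the support line of $K$ that has direction $\tau$ and has
$K$ on its left. Conversely, by the continuity of $\Theta$, each point of the
loop on this line has exactly one parameter $x$ for which $(x,\tau)$ is a
support pair. We use three facts.

\begin{enumerate}
\item The set of support pairs is closed. It is invariant under
$(x,\tau)\mapsto(x\pm1,\tau\pm2\pi)$.
\item The angles paired with a given $x$ form a closed interval, possibly
empty. Its length is less than $\pi$, since the loop does not lie in a line.
\item If $(x,\tau)$ and $(x',\tau')$ are support pairs and $x<x'$, then
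$\tau\le\tau'$. When $x'<x+1$ this holds because
$\tau\le\Theta(x,x')\le\tau'$. The general case then follows from Facts 1
and 2.
\end{enumerate}

Call $\tau$ {\it regular\/} if its support line meets $K$ in just one point.
All but countably many angles are regular. A regular $\tau$ belongs to a unique
support pair $(\sigma(\tau),\tau)$, and for this pair the inequalities in
Equation \ref{support} are strict. We call the parameters $\sigma(\tau)$
{\it exposed\/}. By Facts 1 and 3, the function $\sigma$ is continuous and
nondecreasing on the set of regular angles.

\begin{lemma}
\label{monotone}
On the pairs in $\Sigma$ whose coordinates are both exposed, $\Theta$ is
strictly increasing in each variable.
\end{lemma}

\startproof
Let $x<y<z<x+1$ be exposed. Put $A=\Theta(x,y)$, $B=\Theta(y,z)$ and
$C=\Theta(z,x+1)$. Equation \ref{support} gives $A\le B\le C\le A+2\pi$. These
are the directions of the sides of a triangle. The triangle is nondegenerate
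because its vertices are extreme points of $K$. Its side vectors sum to $0$,
so they do not lie in a closed half-plane. Hence $C-B<\pi$ and $A+2\pi-C<\pi$.
Since $C=\Theta(x,z)+\pi$, we get $A<\Theta(x,z)<B$.
\endproof

\subsection{The Turning Wedge}

For the rest of \S 2 we fix $\alpha\in(0,\pi/2]$. Let
$$p(\tau)=\max_{z\in K}\big(-\im(e^{-i\tau}z)\big)$$
be the support function of $K$. It is Lipschitz, and it has one-sided
derivatives $p'_-\le p'_+$, which are respectively left and right continuous.
The support line of direction $\tau$ meets $K$ in the segment with endpoints
$$P_\pm(\tau)=\big(p'_\pm(\tau)-ip(\tau)\big)e^{i\tau}.$$
These endpoints lie on the loop. They coincide exactly when $\tau$ is regular.

Our moving figure is the wedge formed by the support lines of directions
$\theta-\alpha$ and $\theta+\alpha$. We record the chord joining its contact
points in a frame that turns with it:
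$$X_\pm(\theta)+iY_\pm(\theta)=
e^{-i\theta}\big(P_\pm(\theta+\alpha)-P_\pm(\theta-\alpha)\big).$$
Writing $p_1=p(\theta-\alpha)$ and $p_2=p(\theta+\alpha)$, we define
$$\Phi(\theta)=p_1p_2-\frac{\cos2\alpha}{2}(p_1^2+p_2^2)
-\frac{\sin2\alpha}{2}\int_{\theta-\alpha}^{\theta+\alpha}(p^2-p'^2)\,d\tau.$$
This function is Lipschitz and $2\pi$-periodic. For $\alpha<\pi/2$ it is
$\sin2\alpha$ times the area between $K$ and the tip of the wedge. For
$\alpha=\pi/2$ it is half the squared width. The proofs use only the formula.

\begin{lemma}
\label{sweep}
The one-sided derivatives of $\Phi$ are $\Phi'_\pm=X_\pm Y_\pm$. Also
$Y_+\ge Y_-$, with equality exactly when $\theta-\alpha$ and $\theta+\alpha$
are both regular.
\end{lemma}

\startproof
Fix one of the two signs and drop it from the notation. We have
$$X+iY=(p_2'-ip_2)e^{i\alpha}-(p_1'-ip_1)e^{-i\alpha}.$$
Squaring this and taking half the imaginary part gives
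$$XY=p_1'p_2+p_1p_2'-(p_1p_1'+p_2p_2')\cos2\alpha
-\frac{\sin2\alpha}{2}\big(p_2^2-p_2'^2-p_1^2+p_1'^2\big).$$
The right side is $\Phi'$. The second statement follows from
\begin{equation}
\label{offset}
Y=(p_1'+p_2')\sin\alpha-(p_2-p_1)\cos\alpha,
\end{equation}
because $\sin\alpha>0$.
\endproof

Geometrically, Lemma \ref{sweep} is the classical fact that a turning tangent
segment of length $\ell$ sweeps out area at the rate $\ell^2/2$, applied to
both sides of the wedge.

\subsection{The Ridge}
\label{ridge}

When $\theta\pm\alpha$ are both regular, we write
$$s(\theta)=\sigma(\theta-\alpha),\qquad t(\theta)=\sigma(\theta+\alpha).$$

\begin{lemma}
\label{maximum}
Suppose that $\Phi$ attains its maximum at $\theta$. Then $\theta\pm\alpha$
are regular, $(s(\theta),t(\theta))\in\Sigma$, and
$\Theta(s(\theta),t(\theta))=\theta$.
\end{lemma}

\startproof
For any $\phi$, and any support pairs $(s,\phi-\alpha)$ and $(t,\phi+\alpha)$,
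Facts 1--3 give $s\le t<s+1$. Here we use that $2\pi-2\alpha\ge\pi$.

Suppose that some $x$ is paired with both $\theta-\alpha$ and $\theta+\alpha$.
Let $\tau$ be the largest angle paired with $x$. For almost every
$\phi\in(\theta,\tau-\alpha)$ we have $s(\phi)=t(\phi)=x$, and so
$\Phi'(\phi)=0$. For almost every $\phi\in(\tau-\alpha,\tau)$ we have
$s(\phi)=x<t(\phi)$ and
$$\phi<\tau\le\Theta(x,t(\phi))<\phi+\alpha.$$
At such $\phi$, both $X$ and $Y$ are positive. Integrating Lemma \ref{sweep}
gives $\Phi(\tau)>\Phi(\theta)$, a contradiction.

So any support pairs $(s,\theta-\alpha)$ and $(t,\theta+\alpha)$ have
$(s,t)\in\Sigma$, and Equation \ref{support} gives
$|\Theta(s,t)-\theta|\le\alpha$. For $\alpha<\pi/2$ this shows that
$X_\pm(\theta)>0$. For $\alpha=\pi/2$ the same holds because $X_\pm$ is the
width of $K$. At a maximum we have $\Phi'_-\ge0\ge\Phi'_+$, and therefore
$Y_-\ge0\ge Y_+$. By Lemma \ref{sweep}, both angles are regular and $Y=0$.
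Hence $\Theta(s,t)=\theta$.
\endproof

\begin{corollary}
\label{constant}
If $\Phi$ is constant, then $\gamma$ is convex. If $\Phi$ is constant for
every $\alpha\in(0,\pi/2]$, then $\gamma$ is a circle.
\end{corollary}

\startproof
If $\Phi$ is constant, then every angle is regular and $Y\equiv0$. The map
$\sigma$ is then continuous and onto $\R$. So the loop lies in $\partial K$,
and hence equals $\partial K$. By Equation \ref{offset}, the Fourier
coefficients of $p$ satisfy
$$(k\cos k\alpha\,\sin\alpha-\sin k\alpha\,\cos\alpha)\,\widehat p(k)=0.$$
(This equation is familiar from Gutkin's work [{\bf G}].) The first factor is
$(k-k^3)\alpha^3/3+O(\alpha^5)$. If the equation holds for all $\alpha$, then
$\widehat p(k)=0$ for $|k|\ge2$, and $K$ is a disk.
\endproof

Now suppose that $\Phi$ is not constant. Choose a component
$[\theta_1,\theta_2]$ of the set where $\Phi$ attains its maximum. We call it
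the {\it ridge\/}. It may be a single point. Put $s_j=s(\theta_j)$ and
$t_j=t(\theta_j)$. The functions $s(\theta)$ and $t(\theta)$ are continuous
and nondecreasing on the ridge. Hence every point of $[s_1,s_2]$ and of
$[t_1,t_2]$ is exposed.

\begin{lemma}
\label{move}
Let $\phi\le\psi\le\phi+\alpha$, with $\phi$ and $\psi$ in the ridge. Then
$[s(\phi),s(\psi)]\times[t(\phi),t(\psi)]\subset\Sigma$. If
$\psi=\phi+\alpha$, then $s(\phi)<s(\psi)$ and $t(\phi)<t(\psi)$.
\end{lemma}

\startproof
Fact 3 gives $s(\psi)\le t(\phi)$ and $t(\psi)\le s(\phi)+1$. We exclude four
equalities, using the strict form of Equation \ref{support}.
\begin{itemize}
\item If $s(\psi)=t(\phi)$, then $\Theta(s(\phi),t(\phi))<\psi-\alpha\le\phi$.
\item If $t(\psi)=s(\phi)+1$, then
$\Theta(s(\phi),t(\phi))<\psi+\alpha-\pi\le\phi$.
\item If $\psi=\phi+\alpha$ and $s(\phi)=s(\psi)$, then
$\Theta(s(\phi),t(\phi))>\psi-\alpha=\phi$.
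\item If $\psi=\phi+\alpha$ and $t(\phi)=t(\psi)$, then
$\Theta(s(\psi),t(\psi))<\phi+\alpha=\psi$.
\end{itemize}
Each conclusion contradicts Lemma \ref{maximum}.
\endproof

The function $\Phi$ drops below its maximum arbitrarily close to each end of
the ridge. So there are strictly monotone sequences
$\theta_n^-\uparrow\theta_1$ and $\theta_n^+\downarrow\theta_2$, with all the
angles $\theta_n^-\pm\alpha$ and $\theta_n^+\pm\alpha$ regular, such that
$\Phi'(\theta_n^-)>0>\Phi'(\theta_n^+)$. Suppressing $n$, we write
$$a=s(\theta^-),\qquad b=s(\theta^+),\qquad
c=t(\theta^-),\qquad d=t(\theta^+).$$
As $n\to\infty$ we have $a\uparrow s_1$, $b\downarrow s_2$, $c\uparrow t_1$
and $d\downarrow t_2$, not necessarily strictly. For large $n$, the pairs
$(a,c)$ and $(b,d)$ lie in $\Sigma$, and Lemma \ref{sweep} gives
\begin{equation}
\label{signs}
\theta^-<\Theta(a,c)<\theta^-+\alpha,\qquad
\theta^+-\alpha<\Theta(b,d)<\theta^+.
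\end{equation}
This change of sign is what we need from the area formula.

\section{Fences}

\subsection{Walls and Fences}

In \S 3 we allow any $\alpha\in[0,\pi]$. Given a margin $\delta\in(0,1)$, we
consider four conditions on a point $(s,t)\in\Sigma$. Each inequality is
required for all $\eta\in(0,\delta]$.
\begin{align*}
L_1:&\quad \Theta(s-\eta,s)+\alpha\le\Theta(s,t)-\delta,\\
H_1:&\quad \Theta(s,s+\eta)+\alpha\ge\Theta(s,t)+\delta,\\
L_2:&\quad \Theta(t-\eta,t)-\alpha\le\Theta(s,t)-\delta,\\
H_2:&\quad \Theta(t,t+\eta)-\alpha\ge\Theta(s,t)+\delta.
\end{align*}
An {\it $\alpha$-fence\/} consists of two paths in $\Sigma$, called upper and
lower, with a common start and a common finish, such that the following is
true for some single margin.
\begin{itemize}
\item The start satisfies $L_1$ and $L_2$. The finish satisfies $H_1$ and
$H_2$.
\item Each point of the upper path satisfies $L_1$ or $H_2$.
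\item Each point of the lower path satisfies $L_2$ or $H_1$.
\end{itemize}
By Equation \ref{flip}, the map $(s,t)\mapsto(t,s+1)$ carries an
$\alpha$-fence to a $(\pi-\alpha)$-fence. It exchanges the two subscripts and
the two paths.

We build fences out of walls. A parameter $x$ is a {\it high wall of angle
$\phi$\/} if $\Theta(x,x+\eta)\ge\phi$ for all small $\eta>0$. It is a
{\it low wall of angle $\phi$\/} if $\Theta(x-\eta,x)\le\phi$ for all small
$\eta>0$. A high wall remains one if we decrease the angle, and a low wall
remains one if we increase it. If $(x,\tau)$ is a support pair, then $x$ is a
wall of both kinds, of angle $\tau$.

The {\it level\/} of a wall of angle $\phi$ is $\phi+\alpha$ when we use it as
a first coordinate in $\Sigma$, and $\phi-\alpha$ when we use it as a second
coordinate. Consider a point of $\Sigma$ that has a wall as one of its
coordinates. A low wall {\it holds\/} at this point if its level is less than
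$\Theta$ there, and a high wall {\it holds\/} if its level is greater than
$\Theta$. If a wall holds along a compact segment, then the corresponding
condition $L_j$ or $H_j$ is satisfied along the segment with a uniform margin.

\begin{lemma}
\label{box}
Let $a',c'$ be low walls and let $b',d'$ be high walls. Suppose that the
rectangle bounded by $s=a'$, $s=b'$, $t=c'$ and $t=d'$ lies in $\Sigma$, and
that each wall holds along its side. Then there is an $\alpha$-fence. We do
not assume that $a'<b'$ or that $c'<d'$.
\end{lemma}

\startproof
Follow the sides from $(a',c')$ to $(b',d')$. The upper path goes through
$(a',d')$, and the lower path goes through $(b',c')$.
\endproof

\subsection{The Degree Argument}

The next proof is a variant of the Poincar\'e--Miranda argument.

\begin{lemma}
\label{degree}
If there is an $\alpha$-fence, then there is an $\epsilon>0$ such that
$\gamma$ inscribes $Q(\alpha',\beta',\kappa,\lambda)$ whenever
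$|\alpha'-\alpha|,|\beta'-\alpha|,\kappa,\lambda<\epsilon$. The copy graces
$\gamma$ and has diameter at least $\epsilon$.
\end{lemma}

\startproof
Let $\delta$ be the margin of the fence, and let $D$ be a closed disk. We
define a loop $(S,T,u,v):\partial D\to\Sigma\times[0,1]^2$ in four stages.
\begin{enumerate}
\item $(S,T)$ rests at the start, while $(u,v)$ moves along two sides of the
square, from $(1,0)$ through $(0,0)$ to $(0,1)$.
\item $(S,T)$ traverses the upper path, while $(u,v)=(0,1)$.
\item $(S,T)$ rests at the finish, while $(u,v)$ moves along the other two
sides, through $(1,1)$ to $(1,0)$.
\item $(S,T)$ traverses the lower path backwards, while $(u,v)=(1,0)$.
\end{enumerate}
At each point of $\partial D$, at least one of the following is true:
\begin{equation}
\label{cases}
u=0\text{ and }L_1,\quad u=1\text{ and }H_1,\quad
v=0\text{ and }L_2,\quad v=1\text{ and }H_2.
\end{equation}
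Since $\Sigma\times[0,1]^2$ is convex, the loop extends continuously over $D$.
For $\xi,\eta>0$ we put
$$r_1=S-(1-u)\xi,\quad r_2=S+u\xi,\quad r_3=T-(1-v)\eta,\quad r_4=T+v\eta.$$
Let $z_j=\gamma(r_j)$ and $\ell=|z_3-z_2|$. By compactness, there are
$\eta_1\in(0,\delta]$ and $\ell_0>0$ such that
$$r_1<r_2<r_3<r_4<r_1+1,\qquad \ell\ge\ell_0,\qquad
|\Theta(r_2,r_3)-\Theta(S,T)|<\delta/2$$
throughout $D\times(0,\eta_1]^2$. Let
$m=\min_x|\gamma(x+\eta_1)-\gamma(x)|$, which is positive, and set
$$\epsilon=\min\big(\delta/2,\ \ell_0,\ m/{\rm diam}(K)\big).$$

Now let $\alpha',\beta',\kappa,\lambda$ be as in the statement. Choose
$\eta_0\in(0,\eta_1)$ so that
$|\gamma(x+\eta_0)-\gamma(x)|<\ell_0\min(\kappa,\lambda)$ for all $x$. On the
$4$-ball $B=D\times[\eta_0,\eta_1]^2$, define $G:B\to\R^4$ by
\begin{align*}
G_1&=\Theta(r_1,r_2)+\alpha'-\Theta(r_2,r_3), &
G_3&=|z_2-z_1|-\kappa\ell,\\
G_2&=\Theta(r_3,r_4)-\beta'-\Theta(r_2,r_3), &
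G_4&=|z_4-z_3|-\lambda\ell.
\end{align*}
We compare $G$ with the map
$$N=(2u-1,\ 2v-1,\ 2\xi-\eta_0-\eta_1,\ 2\eta-\eta_0-\eta_1).$$
At each point of $\partial B$ there is an index $j$ with $G_jN_j>0$. Over
$\partial D$, Equation \ref{cases} provides $j=1$ or $j=2$. When $\xi$ or
$\eta$ equals $\eta_0$ or $\eta_1$, our choice of constants provides $j=3$ or
$j=4$. So the straight-line homotopy from $G$ to $N$ has no zero on
$\partial B$.

The map $(u,v)$ takes $\partial D$ once around the square, so $N$ has degree
$\pm1$. Hence $G$ has a zero. At this zero,
$$z_2-z_1=\kappa e^{-i\alpha'}(z_3-z_2),\qquad
z_4-z_3=\lambda e^{i\beta'}(z_3-z_2).$$
This is the desired quadrilateral.
\endproof

\subsection{Finding Walls}

We also need walls that do not come from support lines. The next lemma plays
the role of the Mean Value Theorem.

\begin{lemma}
\label{hook}
Let $(x,\tau)$ be a support pair.
\begin{enumerate}
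\item If $\Theta(x,y)>\phi>\tau$ for some $y\in(x,x+1)$, then $[x,y)$ contains
a high wall of angle $\phi$.
\item If $\Theta(y,x)<\phi<\tau$ for some $y\in(x-1,x)$, then $(y,x]$ contains
a low wall of angle $\phi$.
\end{enumerate}
\end{lemma}

\startproof
We prove the first statement. The second follows by reflecting the plane and
reversing the parameter. Let $f=\im(e^{-i\phi}\gamma)$. Since
$\phi\in(\tau,\tau+\pi)$, Equation \ref{support} shows that for $t\in(x,x+1)$
$$f(t)>f(x)\quad\Longleftrightarrow\quad\phi<\Theta(x,t)<\phi+\pi.$$
In particular $f(y)>f(x)$. Replace $y$ by the first point after $x$ at which
$f$ takes the value $f(y)$. Then $\sin(\Theta(r,y)-\phi)>0$ for all
$r\in[x,y)$. By continuity, starting from $r=x$, we get
$\Theta(r,y)\in(\phi,\phi+\pi)$ for all these $r$.

Let $w$ minimize $f$ on $[x,y]$. Then $w<y$, and
$\sin(\Theta(w,t)-\phi)\ge0$ for all $t\in(w,y]$. By continuity, starting from
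$t=y$, we get $\Theta(w,t)\in[\phi,\phi+\pi]$ for all these $t$. So $w$ is the
desired wall.
\endproof

\section{The Construction}

\subsection{The Flat Case}

\begin{lemma}
\label{flat}
If $\gamma$ is not convex, then there is a $0$-fence.
\end{lemma}

\startproof
Let $(x,y)$ be a maximal open interval that $\gamma$ maps into the interior of
$K$. It has length less than $1$. Let $\tau$ be the largest angle paired with
$x$. By Fact 3, angles larger than $\tau$ are paired only with parameters that
are at least $y$. Taking a limit, we see that $\tau$ is paired with such a
parameter. By Fact 3 again, $(y,\tau)$ is a support pair. Thus
$\Theta(x,y)=\tau$.

Let $h(r)\ge0$ be the distance from $\gamma(r)$ to the support line of
direction $\tau$. Then $h>0$ on $(x,y)$. Let $[x',x]$ and $[y,y']$ be the
components of $\{h=0\}$ containing $x$ and $y$. The maximum of $h$ occurs at a
point of $\partial K$, and hence somewhere in $(y,x+1)$. So $y'<x'+1$. It
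follows that $[x',x]\times[y,y']\subset\Sigma$. By continuity $\Theta=\tau$ on
this set, so $(x',\tau)$ and $(y',\tau)$ are also support pairs.

Take a small $e>0$. Let $x_0$ be the last point before $x'$ at which $h=e$,
and let $x_1$ be the first such point after $x$. Define $y_0<y$ and $y_1>y'$
in the same way. As $e\to0$, the points $x_0,x_1,y_0,y_1$ tend to $x',x,y,y'$.
Let $\rho$ be the largest of the four distances
$$|\gamma(x_0)-\gamma(x')|,\quad|\gamma(x_1)-\gamma(x)|,\quad
|\gamma(y_0)-\gamma(y)|,\quad|\gamma(y_1)-\gamma(y')|.$$
Then $\rho\to0$.

We have $\sin(\Theta(x,x_1)-\tau)\ge e/\rho$, and so
$\Theta(x,x_1)>\tau+e/\rho$. By Lemma \ref{hook}, the interval $[x,x_1)$
contains a high wall of angle $\tau+e/\rho$. So does $[y',y_1)$. Likewise,
$(x_0,x']$ and $(y_0,y]$ contain low walls of angle $\tau-e/\rho$.

For small $e$, the rectangle $[x_0,x_1]\times[y_0,y_1]$ lies in $\Sigma$, and
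$\Theta$ is close to $\tau$ on it. The corresponding chords have length bounded
below, and their endpoints have heights in $[0,e]$. Hence $|\Theta-\tau|\le Ce$
on the rectangle, with $C$ independent of $e$. Once $\rho<1/C$, all four walls
hold, and Lemma \ref{box} applies.
\endproof

\subsection{Bad Points}

From here through \S\ref{long}, we fix $\alpha\in(0,\pi/2]$ and assume that
$\Phi$ is not constant. Our goal is an $\alpha$-fence. We use the notation of
\S\ref{ridge}, with $n$ large.

The parameters $s(\theta)$ and $t(\theta)$ are walls of both kinds, of level
$\theta$. In particular, $a$ and $c$ are low walls of level $\theta^-$, while
$b$ and $d$ are high walls of level $\theta^+$. By Equation \ref{signs}, they
hold at $(a,c)$ and $(b,d)$ respectively. They may fail elsewhere, because the
loop may double back. We make the following definitions.
\begin{itemize}
\item A point $s\in[a,c)$ is {\it bad for $c$\/} if $\Theta(s,c)\le\theta^-$.
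\item A point $t\in[c,a+1)$ is {\it bad for $a$\/} if $\Theta(a,t)\le\theta^-$.
\item A point $s\in(d-1,b]$ is {\it bad for $d$\/} if $\Theta(s,d)\ge\theta^+$.
\item A point $t\in(b,d]$ is {\it bad for $b$\/} if $\Theta(b,t)\ge\theta^+$.
\end{itemize}
By Lemma \ref{monotone} and Equation \ref{signs}, exposed points are never
bad. The next lemma says that before the loop reaches a bad point, it has to
supply a new wall with room to spare.

\begin{lemma}
\label{bad}
The following statements hold.
\begin{enumerate}
\item If $s$ is bad for $c$, there is a high wall $x\in[a,s)$ of level
$\theta^-+\alpha$ such that no point of $[a,x]$ is bad for $c$.
\item If $t$ is bad for $a$, there is a high wall $y\in[c,t)$ of level
$\theta^-+\alpha$ such that no point of $[c,y]$ is bad for $a$.
\item If $s$ is bad for $d$, there is a low wall $x\in(s,b]$ of level
$\theta^+-\alpha$ such that no point of $[x,b]$ is bad for $d$.
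\item If $t$ is bad for $b$, there is a low wall $y\in(t,d]$ of level
$\theta^+-\alpha$ such that no point of $[y,d]$ is bad for $b$.
\end{enumerate}
Here $x$ is used as a first coordinate and $y$ as a second coordinate.
\end{lemma}

\startproof
For Statements 1 and 2, we may take $s$ or $t$ to be the first bad point.
Equality then holds in the definition. Let $f=\im(e^{-i\theta^-}\gamma)$.
Equation \ref{signs} gives $f(c)>f(a)$.

In Statement 1 we have $f(s)=f(c)>f(a)$. Equation \ref{support} at $a$ then
gives $\Theta(a,s)>\theta^-$. Lemma \ref{hook} provides a high wall in $[a,s)$
of angle $\theta^-$, that is, of level $\theta^-+\alpha$. In Statement 2 we
have $f(t)=f(a)<f(c)$, and so $\Theta(c,t)>\theta^-+\pi$. We get a high wall
in $[c,t)$ of level $\theta^-+\pi-\alpha\ge\theta^-+\alpha$.

For Statements 3 and 4, we take the last bad point and use
$f=\im(e^{-i\theta^+}\gamma)$. Now $f(d)<f(b)$. In Statement 3 we have
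$f(s)=f(d)$, and so $\Theta(s,b)<\theta^+-\pi$. We get a low wall of level
$\theta^+-\pi+\alpha\le\theta^+-\alpha$. In Statement 4 we have $f(t)=f(b)$,
and so $\Theta(t,d)<\theta^+$. We get a low wall of level $\theta^+-\alpha$.
\endproof

The remaining arguments use only Lemmas \ref{monotone}, \ref{maximum},
\ref{move} and \ref{bad}, together with the levels of the walls. This
information is symmetric in the two coordinates, and also in the two ends of
the ridge.

\subsection{Short Ridges}

\begin{lemma}
\label{short}
If $\theta_2-\theta_1<\alpha$, then there is an $\alpha$-fence.
\end{lemma}

\startproof
By Lemmas \ref{move} and \ref{monotone}, the rectangle
$[s_1,s_2]\times[t_1,t_2]$ lies in $\Sigma$, and
$\theta_1\le\Theta\le\theta_2$ on it. So for large $n$ the rectangle
$[a,b]\times[c,d]$ lies in $\Sigma$, and on it we have
\begin{equation}
\label{room}
\theta^+-\alpha<\Theta<\theta^-+\alpha.
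\end{equation}

Call a pair $a',b'\in[a,b]$ {\it good\/} if it has three properties.
\begin{itemize}
\item Either $a'=a$, or $a'$ is a low wall of level $\theta^+-\alpha$.
\item Either $b'=b$, or $b'$ is a high wall of level $\theta^-+\alpha$.
\item No point of the closed interval between $a'$ and $b'$ is bad for $c$ or
for $d$.
\end{itemize}
We claim that a good pair exists for all large $n$. Call $n$ {\it mixed\/} if
$[a,b]$ contains both a point that is bad for $c$ and a point that is bad for
$d$. If $n$ is not mixed, then one of $(a,b)$, $(a,x)$, $(x,b)$ is good, where
$x$ comes from Lemma \ref{bad}. So we may assume that infinitely many $n$ are
mixed.

Suppose first that $s_1<s_2$. Lemma \ref{monotone} gives
$\Theta(s_2,t_1)>\theta_1$ and $\Theta(s_1,t_2)<\theta_2$. Also, $[s_1,s_2]$
contains no bad points. So for large $n$, the points of $[a,b]$ that are bad
for $c$ lie in $[a,s_1)$, and those that are bad for $d$ lie in $(s_2,b]$. For
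large mixed $n$, the pair $(a,x)$ from Statement 1 of Lemma \ref{bad} is
therefore good.

Suppose instead that $s_1=s_2$. Fix $n$. Since $s_1$ is exposed, it has a
neighborhood $U$ that contains no bad points for the index $n$. Choose a mixed
index $k\ge n$ so large that the interval $[a_k,b_k]$ for that index lies in
$U$. Lemma \ref{bad}, applied at the index $k$, gives two walls in
$[a_k,b_k]\subset[a,b]$. One is a low wall of level
$\theta_k^+-\alpha\le\theta_n^+-\alpha$. The other is a high wall of level
$\theta_k^-+\alpha\ge\theta_n^-+\alpha$. They form a good pair for the index
$n$. This proves the claim.

By symmetry, for all large $n$ there is also a good pair $c',d'\in[c,d]$.
Consider the rectangle bounded by $a',b',c',d'$. Each of these walls that is
one of the original walls $a,b,c,d$ holds along its side, because the interval
in the other coordinate has no bad points. Each of the others holds by
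Equation \ref{room}. Now apply Lemma \ref{box}.
\endproof

\subsection{Long Ridges}
\label{long}

When the ridge is long, the rectangle $[a,b]\times[c,d]$ need not lie in
$\Sigma$. This is why we allowed fences that are not rectangles.

\begin{lemma}
\label{longridge}
If $\theta_2-\theta_1\ge\alpha$, then there is an $\alpha$-fence.
\end{lemma}

\startproof
Put
$$s'=s(\theta_1+\alpha),\quad t'=t(\theta_1+\alpha),\quad
s''=s(\theta_2-\alpha),\quad t''=t(\theta_2-\alpha).$$
Lemma \ref{move} gives $s_1<s'$ and $t_1<t'$. By Lemma \ref{monotone}, we have
$\Theta<\theta_1+\alpha$ on $\{s_1\}\times[t_1,t']$ and on
$[s_1,s']\times\{t_1\}$. The same reasoning applies at the other end of the
ridge. So we may fix $n$ large enough that the four rectangles below lie in
$\Sigma$, and
\begin{align}
\Theta<\theta^-+\alpha\quad&\text{on }[a,s_1]\times[c,t']
\text{ and on }[a,s']\times[c,t_1],\label{lowend}\\
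\Theta>\theta^+-\alpha\quad&\text{on }[s_2,b]\times[t'',d]
\text{ and on }[s'',b]\times[t_2,d].\label{highend}
\end{align}
Note that $s'$ and $t'$ are high walls of level $\theta^-+\alpha$, and that
$s''$ and $t''$ are low walls of level $\theta^+-\alpha$.

Suppose that some point of $[a,s_1]$ is bad for $c$. Let $x$ be the wall from
Statement 1 of Lemma \ref{bad}. If some point of $[c,t_1]$ is bad for $a$, let
$y$ be the wall from Statement 2. Otherwise let $y=t'$. In both cases no point
of $[c,y]$ is bad for $a$, since the points of $[t_1,t']$ are exposed. So the
walls $a$ and $c$ hold along their sides of $[a,x]\times[c,y]$. The walls $x$
and $y$ hold by Equation \ref{lowend}. Lemma \ref{box} now gives a fence.

By symmetry, we also get a fence if $[c,t_1]$ has a point that is bad for $a$,
or $[s_2,b]$ has a point that is bad for $d$, or $[t_2,d]$ has a point that is
bad for $b$. Assume that none of these four things happens. We take $(a,c)$ as
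the start and $(b,d)$ as the finish. Equation \ref{signs} gives the required
conditions at these two points. The upper path has five pieces.
\begin{enumerate}
\item The segment from $(a,c)$ to $(a,t')$. The low wall $a$ holds here,
because no point of $[c,t']$ is bad for $a$.
\item The segment from $(a,t')$ to $(s_1,t')$. The high wall $t'$ holds here,
by Equation \ref{lowend}.
\item The path $(s(\phi),t(\phi+\alpha))$, for
$\theta_1\le\phi\le\theta_2-\alpha$. It lies in $\Sigma$ by Lemma \ref{move}.
Equation \ref{support} gives $L_1$ wherever $\Theta\ge\phi+\alpha/2$, and $H_2$
wherever $\Theta\le\phi+\alpha/2$. In both cases the margin is $\alpha/2$.
\item The segment from $(s'',t_2)$ to $(s'',d)$. The low wall $s''$ holds
here, by Equation \ref{highend}.
\item The segment from $(s'',d)$ to $(b,d)$. The high wall $d$ holds here,
because no point of $[s'',b]$ is bad for $d$.
\end{enumerate}
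So each point of this path satisfies $L_1$ or $H_2$, with a uniform margin.
Exchanging the roles of the two coordinates gives the lower path. It passes
through $(s',c)$ and $(s',t_1)$, follows $(s(\phi+\alpha),t(\phi))$, and then
passes through $(s_2,t'')$ and $(b,t'')$.
\endproof

\subsection{The End of the Proof}
\label{end}

\noindent
{\bf Proof of Theorem \ref{nonconvex}:}
Lemma \ref{flat} gives a $0$-fence. For $\alpha\in(0,\pi/2]$, Corollary
\ref{constant} shows that $\Phi$ is not constant, so Lemma \ref{short} or
Lemma \ref{longridge} gives an $\alpha$-fence. The map $(s,t)\mapsto(t,s+1)$
supplies fences for the remaining $\alpha\in[0,\pi]$. Apply Lemma \ref{degree}
to each $\alpha$. This gives an open cover of the compact segment
$\{(\alpha,\alpha):0\le\alpha\le\pi\}$ in the plane of angle pairs. A finite
subcover contains a neighborhood of the segment, and it yields a single
$\epsilon$.
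\endproof

\noindent
{\bf Proof of Theorem \ref{circle}:}
By Corollary \ref{constant}, there is some $\alpha\in(0,\pi/2]$ for which
$\Phi$ is not constant. Lemmas \ref{short} and \ref{longridge} give an
$\alpha$-fence. Lemma \ref{degree} then gives a nonempty open set of inscribed
shapes, since $(\alpha',\beta',\kappa,\lambda)$ are local coordinates on the
space of shapes.
\endproof

For convex loops we use the following result, which is the theorem called
``Common generalization'' in the introduction of [{\bf M2}].

\begin{theorem}[Matschke]
\label{convex}
Let $z_1z_2z_3z_4$ be a convex cyclic quadrilateral. Let $\omega_1$ be the
angle between the vectors $z_2-z_1$ and $z_3-z_4$, and let $\omega_2$ be the
angle between $z_3-z_2$ and $z_4-z_1$, both taken in $(-\pi,\pi)$. If all the
inner angles of a convex Jordan loop exceed $\min(|\omega_1|,|\omega_2|)$,
then the loop inscribes the quadrilateral.
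\end{theorem}

\noindent
{\bf Proof of Theorem \ref{main}:}
Label $Q$ counterclockwise, with short sides $z_1z_2$ and $z_3z_4$. Then $Q$
is similar to $Q(\alpha,\beta,\kappa,\lambda)$, where $\alpha,\beta\in(0,\pi)$
and $\kappa,\lambda<\epsilon/(1-2\epsilon)$. The angle between the long sides
is
$$\omega_2=\arg(1+\kappa e^{-i\alpha}+\lambda e^{i\beta}).$$
For small $\epsilon$ we have $|\omega_2|\le\arcsin(\kappa+\lambda)$. The
exterior angles at $z_2$ and $z_4$ are $\alpha$ and $\pi+\omega_2-\beta$. They
sum to $\pi$ because $Q$ is cyclic. Hence $\beta-\alpha=\omega_2$, and this
tends to $0$ with $\epsilon$, uniformly in $Q$.

If $\gamma$ is not convex, then Theorem \ref{nonconvex} applies once
$\epsilon$ is small. If $\gamma$ is convex, then its inner angles have a
positive lower bound, because $K$ is bounded and contains a disk. In this case
Theorem \ref{convex} applies once $\epsilon$ is small.
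\endproof

\noindent
{\bf Remark:}
Here is the counterexample promised in the introduction. Let $ABCD$ be a
convex quadrilateral with right angles at $B$ and $D$, and with angle
$\omega<\pi/6$ at $A$. It is cyclic, and its adjacent sides $BC$ and $CD$ have
length at most $|AC|\sin\omega$. We may arrange that the outward normals of
$AB$, $BC$, $CD$, $DA$ have directions $0$, $\pi/2$, $\pi/2+\omega$,
$\pi+\omega$. Suppose that the four vertices lie on an equilateral triangle. An
edge through $C$ has its outward normal in $[\pi/2,\pi/2+\omega]$. The normals
of the other two edges then lie in $(\pi+\omega,2\pi)$, so these edges can meet
the quadrilateral only at $A$. This puts $B$, $C$ and $D$ on a single edge,
which is impossible. So the equilateral triangle misses cyclic quadrilaterals
with two arbitrarily short adjacent sides.

\section{References}

\begingroup
\setlength{\parindent}{0pt}
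\setlength{\parskip}{8pt}

[{\bf AA}] A. Akopyan and S. Avvakumov, {\it Any cyclic quadrilateral can be
inscribed in any closed convex smooth curve\/}, Forum Math. Sigma {\bf 6}
(2018), e7.

[{\bf AI1}] T. Asano and Y. Ike, {\it The rectifiable rectangular peg
problem\/}, arXiv:2412.21057.

[{\bf AI2}] T. Asano and Y. Ike, {\it Liouville regular Jordan curves\/},
arXiv:2609.11598 (2026).

[{\bf B}] A. Barber, {\it Inscriptions of isosceles trapezoids in Jordan
curves\/}, arXiv:2604.27717 (2026).

[{\bf F}] A. T. H. Fung, {\it Every Jordan curve inscribes uncountably many
rhombi\/}, arXiv:2010.05101 (2020).

[{\bf G}] E. Gutkin, {\it Capillary floating and the billiard ball problem\/},
J. Math. Fluid Mech. {\bf 14} (2012).

[{\bf GL1}] J. E. Greene and A. Lobb, {\it Cyclic quadrilaterals and smooth
Jordan curves\/}, Invent. Math. {\bf 234} (2023), 931--935.

[{\bf GL2}] J. E. Greene and A. Lobb, {\it Jordan curves inscribe a positive
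measure of rectangles\/}, arXiv:2604.17116 (2026).

[{\bf H}] H. Hopf, {\it \"Uber die Drehung der Tangenten und Sehnen ebener
Kurven\/}, Compositio Math. {\bf 2} (1935), 50--62.

[{\bf K}] R. N. Karasev, {\it A note on Makeev's conjectures\/}, J. Math. Sci.
{\bf 212} (2016).

[{\bf M1}] B. Matschke, {\it A survey on the Square Peg Problem\/}, Notices
Amer. Math. Soc. {\bf 61} (2014), 346--352.

[{\bf M2}] B. Matschke, {\it Quadrilaterals inscribed in convex curves\/},
Trans. Amer. Math. Soc. {\bf 374} (2021); arXiv:1801.01945.

[{\bf Mak}] V. V. Makeev, {\it On quadrangles inscribed in a closed curve\/},
Math. Notes {\bf 57} (1995), 91--93.

[{\bf P}] I. Pak, {\it Lectures on Discrete and Polyhedral Geometry\/}, online
book.

[{\bf S1}] R. E. Schwartz, {\it Rectangle coincidences and sweepouts\/},
arXiv:1809.03070 (2018).

[{\bf S2}] R. E. Schwartz, {\it A trichotomy for rectangles inscribed in
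Jordan loops\/}, arXiv:1804.00740 (2018).

[{\bf T}] T. Tao, {\it An integration approach to the Toeplitz square peg
problem\/}, Forum Math. Sigma {\bf 5} (2017), e30.

\endgroup

\end{document}
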